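\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\renewcommand{\mod}{\operatorname{mod}\nolimits}
\newcommand{\End}{\operatorname{End}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\add}{\operatorname{add}\nolimits}
\newcommand{\ind}{\operatorname{ind}\nolimits}
\newcommand{\udim}{\operatorname{\underline{dim}}\nolimits}
\newcommand{\C}{\mathcal C}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\Gamma}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\dbl}{\rightleftarrows}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Finite type classification]{The finite type classification for 2-Calabi--Yau categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

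\begin{abstract}
We extend both halves of the Fomin--Zelevinsky classification, the test and the list, to all Hom-finite 2-Calabi--Yau categories with a cluster-tilting object. Loops and 2-cycles are allowed. There are finitely many cluster-tilting objects if and only if no sequence of mutations produces a forbidden pair of vertices. In that case the fan of indices is a product of crystallographic arrangements, Dynkin cluster fans, members of one further infinite series, and six exceptional fans. The series and the exceptional fans all come from Jacobian algebras.
\end{abstract}

\maketitle

\section*{Introduction}

The theorem of Fomin and Zelevinsky on cluster algebras of finite type \cite{fz} consists of a test and a list. The test says that a cluster algebra is of finite type exactly when no seed has entries with $|b_{ij}b_{ji}|\geq 4$. The list is that of the Dynkin diagrams. Seven \cite{se} found the minimal quivers which fail the test, and Buan, Reiten and Seven \cite{brs} used cluster-tilted algebras to explain why these match the tame concealed algebras of Happel and Vossieck \cite{hv}.

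The natural setting for this link between representation theory and mutation is a 2-Calabi--Yau category with a cluster-tilting object. In such a category the quivers may have loops and oriented 2-cycles, and then they do not follow the mutation rule. This happens for hypersurface singularities \cite{bikr}, for threefold flops \cite{au}, and for degenerate potentials. Finite type has been understood in special cases. For a non-degenerate potential, Haerizadeh and Yurikusa \cite{hy} show that there are finitely many cluster-tilting objects exactly when the quiver is of Dynkin type. Categories with finitely many \emph{indecomposable} objects are treated in \cite{am1,bikr,bo}. Contraction algebras of flops have finitely many tilting objects with two terms, governed by a hyperplane arrangement \cite{au}. Loops coming from orbifold points are studied in \cite{lm}.

In this paper we prove the test and the list in general. We assume no potential, no enhancement and nothing about the quiver. For a vertex $i$, let $\ell_i$ be the dimension of the local algebra obtained by factoring out the other vertices. We show that there are finitely many cluster-tilting objects if and only if every quiver reached by mutation has the following properties.
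\begin{itemize}
\item[-] For distinct vertices $i,j$ there is at most one arrow from $i$ to $j$.
\item[-] If there is an arrow from $i$ to $j$ and none from $j$ to $i$, then $\ell_i\ell_j\leq 3$.
\end{itemize}
So repeated mutation either exhausts the cluster-tilting objects or meets an obstruction on two vertices.

We then determine the quivers and the fans. A block with a symmetric quiver gives a crystallographic arrangement. Any other block has one of the types $A_n,B_n,D_n,E_6,E_7,E_8,G_2$, or belongs to a new series $D_n^\flat$, or has one of six exceptional types. The largest of these has six vertices and a single 2-cycle, and its fan is a hyperplane section of the cluster fan of type $E_7$. We realize every type in characteristic zero. We do not decide which crystallographic arrangements occur, and we do not classify the categories with a given fan.

The main tool is a quiver attached to each cluster-tilting object which has extra vertices and does obey the mutation rule. Its vertices correspond to the incoming walls of Kontsevich--Soibelman \cite{ks} and Gross--Hacking--Keel--Kontsevich \cite{ghkk}. The idea, and the rule by which such walls mutate, are theirs, but no scattering diagrams are needed here. The difficulty is that the category does not let us mutate at the extra vertices, so the Fomin--Zelevinsky test cannot be applied to this quiver. We show instead that the available mutations turn it into a tree, and then use the cluster category of the tree to see that it is a Dynkin diagram.

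\section{General background}\label{sec1}
In this section we fix notation and collect the known results that we use.

\subsection{Cluster-tilting objects}
Let $\C$ be a Hom-finite, Krull--Schmidt, 2-Calabi--Yau triangulated category over an algebraically closed field $\Bbbk$, with suspension $\Sigma$. Let $T=T_1\oplus\dots\oplus T_n$ be a basic cluster-tilting object. Put $\G=\End(T)^{\rm op}$ and $F=\Hom(T,-)\colon\C\to\mod\G$. Let $P_i$, $I_i$, $S_i$ be the indecomposable projective, injective and simple modules. We say that $\C$ is of \emph{finite type} if it has finitely many basic cluster-tilting objects. An object is \emph{reachable} if it is a summand of one obtained from $T$ by mutations.

The quiver of $\G$ has $\dim\Ext^1(S_i,S_j)$ arrows from $i$ to $j$. Two distinct vertices are joined by a \emph{single edge} if there is exactly one arrow between them, and by a \emph{double edge} if there is exactly one in each direction. For a set $I$ of vertices, $\G_I$ is the factor algebra by the vertices outside $I$. We put $\ell_i=\dim\G_{\{i\}}$, so that $\ell_i>1$ exactly when there is a loop at $i$.

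Let $N=K_0(\mod\G)$, with basis $e_i=\udim S_i$, and let $N^+$ be the set of non-zero dimension vectors. The dual lattice is $M=K_0(\add T)$, with dual basis $[T_i]$. Each object $X$ lies in a triangle $T^1\to T^0\to X\to\Sigma T^1$ with $T^0,T^1\in\add T$, and its \emph{index} is $\ind X=[T^0]-[T^1]$. For $\theta\in M_\RR$, a module $L$ is \emph{$\theta$-semistable} if $\theta(L)=0$ and $\theta\leq0$ on its submodules. It is \emph{$\theta$-stable} if the inequality is strict on the proper non-zero ones.

\subsection{The fan}\label{fan}
The following is contained in \cite{iy,dk,air,dij}. For a basic rigid object $R$, the indices of its summands span a cone, and these cones form a simplicial fan in $M_\RR$, the \emph{fan of $\G$}. Its maximal cones, the \emph{chambers}, correspond to the cluster-tilting objects, and are spanned by bases of $M$. Each cone of codimension one, or \emph{wall}, lies in two chambers, which are related by mutation. The objects $T$ and $\Sigma T$ give the positive and negative orthants, and no cone has points on both sides of a coordinate hyperplane. If only finitely many cluster-tilting objects are reachable, then there are no others and the fan is complete.

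We also need reduction \cite{iy,ja,bst,as}. Let $R$ be basic rigid, with cone $\sigma$. The objects $X$ with $\Hom(R,\Sigma X)=0$, modulo morphisms factoring through $\add R$, form a 2-Calabi--Yau category $\C_R$. Its cluster-tilting objects are those of $\C$ having $R$ as a summand. The $\theta$-semistable modules, for $\theta$ in the relative interior of $\sigma$, form a wide subcategory $\W_R$ of $\mod\G$. It is equivalent to $\mod\G_R$, where $\G_R$ is the algebra of the Bongartz completion of $R$, taken in $\C_R$ (see \cite[Theorem 3.8 and Section 4]{ja}). The simple objects of $\W_R$ give a basis of $N\cap\sigma^\perp$. Restriction to this sublattice identifies the cones containing $\sigma$ with the fan of $\G_R$ \cite[Theorem 4.5]{as}. If $R=\bigoplus_{i\notin I}T_i$, then $\G_R=\G_{\Sigma R}=\G_I$.

Suppose that $\sigma$ is a wall. Then $\W_R$ has one simple object, a brick $S$, and we call the primitive vector $\udim S\in N^+$ the \emph{normal} of the wall. Its \emph{weight} is $\dim\G_R$. The weight depends only on $S$, and equals $1$ exactly when $\Ext^1(S,S)=0$. It is also the dimension of $\End_{\C_R}(X)$ for either complement $X$ of $R$, since the suspension of $\C_R$ exchanges the two. Hence it is independent of $T$ and is preserved by $\Sigma$. A wall with normal $e_i$ has weight $\ell_i$. A chamber is determined by the normals of its walls together with signs, so $\C$ is of finite type if there are finitely many normals.

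\subsection{The skew form}
By Palu \cite[Theorem 3.4]{pa}, the formula
$$\omega(L,L')=\dim\Ext^1(L,L')-\dim\Ext^1(L',L)-\dim\Hom(L,L')+\dim\Hom(L',L)$$
defines a skew-symmetric form on $N$. It restricts to the corresponding form on each $\W_R$. Put $p(s)=\omega(s,-)\in M$, and call $s$ \emph{active} if $p(s)\neq0$. A vertex $i$ is active if $e_i$ is. By \cite[Lemma 2.3, Proposition 2.2]{pa}, for each object $X$ and each triangle $X\to Z\to Y\to\Sigma X$ we have
\begin{gather}
\ind X+\ind\Sigma^{-1}X=-p(\udim FX),\label{shift}\\
\ind Z=\ind X+\ind Y+p\bigl(\udim\operatorname{Coker}(FZ\to FY)\bigr).\label{tri}
\end{gather}

Let $T'$ be the mutation of $T$ at $k$, with exchange triangles $T_k^*\to U\to T_k\to$ and $T_k\to U'\to T_k^*\to$. Then $\ind T_k^*=[U']-[T_k]$, and \eqref{tri} gives
\begin{equation}\label{UU}
[U]-[U']=\ell_k\,p(e_k).
\end{equation}
We identify $K_0(\add T')$ with $M$ by means of $\ind$, and the dual lattices accordingly. The simple modules for $T'$ then have classes $-e_k$ and $e_j+u'_je_k$, where $u'_j$ is the multiplicity of $T_j$ in $U'$. Now $T_j$ occurs in $U'$ only if there is an arrow $j\to k$, and in $U$ only if there is an arrow $k\to j$. So \eqref{UU} shows that
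\begin{equation}\label{newsimple}
u_j'=\ell_k[\omega(e_j,e_k)]_+\quad\text{unless there are arrows both ways between $j$ and $k$},
\end{equation}
where $[x]_+=\max(x,0)$. By \eqref{UU} and the rule of Dehy and Keller \cite[Section 3]{dk}, whose proof uses only the exchange triangles, the index of a rigid object with respect to $T'$ is obtained from its index with respect to $T$ by the map
\begin{equation}\label{phi}
\varphi(\theta)=\theta+\ell_k\,[\theta(e_k)]_+\,p(e_k).
\end{equation}
So $\varphi$ carries the fan for $T$ to the fan for $T'$, and it preserves weights.

\section{The test and the list}
In this section we state the two main results. Consider the following condition on a cluster-tilting object.
\begin{itemize}
\item[$(*)$] For $i\neq j$ there is at most one arrow from $i$ to $j$, and $\ell_i\ell_j\leq3$ whenever $i$ and $j$ are joined by a single edge.
\end{itemize}

\begin{thm}\label{test}
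The category $\C$ is of finite type if and only if every cluster-tilting object reachable from $T$ satisfies $(*)$.
\end{thm}

The table below shows quivers without their loops. A dash is a single edge and $\dbl$ is a double edge. The active vertices are those on single edges, and they have $\ell_i=1$ except as shown for $a$. To each row we attach a quiver $\Delta$. Its vertices are the vectors $e_i$ with $i$ active, each taken $\ell_i$ times, together with the extra vectors listed. There are $[\omega(s,s')]_+$ arrows from $s$ to $s'$. The single edges are oriented so that each vertex of $\Delta$ is a source or a sink. We abbreviate $e_a+e_g$ to $a+g$, and so on.

{\small
$$
\begin{array}{l|l|c|l|l|l}
\text{type}&\text{quiver}&\ell_a&\text{extra vectors}&\Delta&\text{hyperplanes}\\ \hline
A_n,D_n,E_n&\text{Dynkin quiver, } n\geq2&&&\text{same}&\\
B_n\ (n\geq2)&a-c_1-\dots-c_{n-1}&2&&D_{n+1}&\\
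G_2&a-c_1&3&&D_4&\\
D_n^\flat\ (n\geq3)&g\dbl a-c_1-\dots-c_{n-2}&1&a+g&D_n&g\\
B_3^\flat&g\dbl a-c_1&2&a+g&D_4&g\\
D_4^\sharp&h\dbl g\dbl a-c_1&1&a+g,\ a+g+h&D_4&g,\ h,\ g+h\\
A_5^\circ&d-b\dbl a-c_1&1&a+b&A_5&\\
B_5^\circ&d-b\dbl a-c_1&2&a+b&D_6&\\
D_6^\circ&d-b\dbl a-c_1-c_2&1&a+b&D_6&\\
E_7^\circ&d-b\dbl a-c_1-c_2-c_3&1&a+b&E_7&
\end{array}
$$}

Here $D_3=A_3$. The \emph{fan of a row} is defined as follows. Take the fan of the path algebra $\Bbbk\Delta$ in $\RR^{\Delta_0}$, that is, the cluster fan of $\Delta$. Pull it back along $\rho\colon\theta\mapsto(\theta(s))_{s\in\Delta_0}$, and cut it by the hyperplanes orthogonal to the vectors in the last column.

\begin{thm}\label{list}
Let $\C$ be of finite type. Then $T$ can be chosen so that each block of $\G$ satisfies one of the following.
\begin{itemize}
\item[(a)] Its quiver is symmetric, and its fan is the fan of a crystallographic hyperplane arrangement.
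\item[(b)] Its quiver and its fan are those of a row of the table.
\end{itemize}
\end{thm}

Crystallographic arrangements \cite{cu} are the simplicial ones in which each normal is an integral combination of the normals of any given chamber. They are classified in \cite{ch}. In Section \ref{sec7} we show that every row of the table occurs.

\section{Walls}
In this section we study inactive walls and algebras with two vertices. The first proof uses the description of Hom-spaces by tropical $F$-polynomials, as in \cite{fei}.

\begin{lem}\label{inactive}
There are only finitely many inactive normals. In particular, $\C$ is of finite type if $\omega=0$.
\end{lem}

\begin{proof}
Let $X$ be rigid with index $\theta$, and let $\Sigma T'$ be its largest summand in $\add\Sigma T$. For each module $L$ we have the Auslander--Reiten formula
$$\theta(L)=\dim\Hom(FX,L)-\dim\Hom(L,\tau FX)-\dim\Hom(FT',L).$$
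The last two terms vanish if $L$ is generated by $FX$. Hence $\dim FX=\dim\Hom(FX,D\G)$ is the maximum of $\theta(L)$ over the submodules $L$ of $D\G$. On each chamber, therefore, $\dim FX$ is given by one of finitely many linear forms in $\theta$.

Let $R$ define a wall with inactive normal $s$. Let $X$ be its Bongartz complement and $X^*\to U\to X\to$ the exchange triangle. The cokernel of $FU\to FX$ is a non-zero object of $\W_R$. Thus $\ind U=\ind X+\ind X^*$ by \eqref{tri}, whereas $\dim FU<\dim FX+\dim FX^*$. So the linear forms on the two sides of the wall are different, and $s$ is proportional to their difference.
\end{proof}

If $n=2$ and $\C$ is of finite type, the indecomposable rigid objects form a cycle, in which neighbours span a chamber.

\begin{prop}\label{ranktwo}
Let $n=2$.
\begin{itemize}
\item[(a)] If $\omega=0$, then $\Sigma$ acts on the cycle as the half turn, and the fan with its weights is invariant under $\theta\mapsto-\theta$.
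\item[(b)] Suppose there is a single edge $2\to1$. Then $\C$ is of finite type if and only if $\ell_1\ell_2\leq3$. In this case the cycle has at least five vertices, and $\Sigma$ rotates it by two steps in the direction from $T_2$ to $T_1$.
\end{itemize}
\end{prop}

\begin{proof}
Part (a) follows from Lemma \ref{inactive} and \eqref{shift}.

In (b) we have $\Hom(T_2,T_1)=0$, so $T_1\oplus\Sigma T_2$ is cluster-tilting. List the reachable indecomposables as $X_i$, for $i\in\ZZ$, with $X_i\oplus X_{i+1}$ cluster-tilting, $X_0=T_2$ and $X_1=T_1$. Then $X_2=\Sigma T_2$ and $X_3=\Sigma T_1$, so $\Sigma X_i=X_{i+2}$ for all $i$. Put $x_i=\ind X_i$. We have $x_0=(0,1)$, and \eqref{shift} gives $x_{-1}=(-1,\ell_1)$. The vectors $x_0,x_{-1},\dots$ stay in the quadrant $\{(-a,b)\mid a,b\geq0\}$ until they reach $(-1,0)$, and they reach it exactly when $\C$ is of finite type.

Suppose $x_i=(-a,b)$ and $x_{i-2}=(-a',b')$ both lie in this quadrant. Then $FX_i$ is the cokernel of a map $P_1^a\to P_2^b$ and the kernel of a map $I_1^{a'}\to I_2^{b'}$. Since $S_2$ does not occur in $P_1$, nor $S_1$ in $I_2$, we get $\udim FX_i=(\ell_1a',\ell_2b)$. So \eqref{shift} reads
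$$a+a'=\ell_2b,\qquad b+b'=\ell_1a'.$$
This is the Coxeter transformation of the Cartan matrix with off-diagonal entries $-\ell_1,-\ell_2$. For $\ell_1\ell_2\geq4$ it never produces $(-1,0)$ from $x_0$ or $x_{-1}$. For $\ell_1\ell_2\leq3$ it cannot keep them in the quadrant forever. Finally, the objects $X_{-1},\dots,X_3$ are distinct.
\end{proof}

A multiple arrow gives a Kronecker factor algebra, which has infinitely many $\tau$-rigid modules. Applying this and Proposition \ref{ranktwo} to reductions with two vertices, we see that $(*)$ holds for $T$ if and only if all reductions at summands of $T$ with $n-2$ terms are of finite type. In particular, $(*)$ is necessary in Theorem \ref{test}.

\begin{lem}\label{plane}
Let $\C$ be of finite type, and let $s$ be an inactive normal. Then $s^\perp$ is a union of walls, all of the same weight.
\end{lem}

\begin{proof}
Take a wall with normal $s$ and a facet $\sigma$ of this wall. The form $\omega$ vanishes on the rank two lattice $N\cap\sigma^\perp$, since this contains $s$. By Proposition \ref{ranktwo}(a), there is a wall in $s^\perp$ of the same weight on the other side of $\sigma$. So the union of the walls in $s^\perp$ of this weight has no boundary in $s^\perp$.
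\end{proof}

Thus the fan is that of a hyperplane arrangement when $\omega=0$. It is crystallographic because each chamber is spanned by a basis of $M$. This gives case (a) of Theorem \ref{list}.

\begin{lem}\label{form}
If the mutation $T'$ of $T$ satisfies $(*)$, then $T$ and $T'$ define the same form $\omega$ on $N$.
\end{lem}

\begin{proof}
We show more generally that, for $T'$ satisfying $(*)$, the form of $T$ on the basis dual to $\ind T_1',\dots,\ind T_n'$ is the form of $T'$ on its simple modules. To compare one entry, reduce at the other $n-2$ summands of $T'$. This brings us to finite type with $n=2$. By Proposition \ref{ranktwo}, the form of any cluster-tilting object can then be read off from the action of $\Sigma$ on the cycle. It is zero for the half turn, and otherwise it is $\pm1$ according to the direction of rotation. These cases exclude each other. It remains to note that all chambers, with their rays taken in cyclic order, give bases of the same orientation.
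\end{proof}

\begin{lem}\label{walk}
Let $\C$ be of finite type and $r\in M_\RR$. Transport $r$ along mutations by the maps \eqref{phi}. There is a sequence of mutations, each at a vertex $k$ with $r(e_k)<0$, after which $r(e_i)\geq0$ for all $i$. The same holds with both inequalities reversed.
\end{lem}

\begin{proof}
Choose a generic $\theta$ in the positive orthant, so small that $r+\theta$ lies in a chamber containing $r$. The segment from $\theta$ to $r+\theta$ crosses finitely many walls. The first lies in some $e_k^\perp$ with $r(e_k)<0$. The rest of the segment lies in a half-space on which $\varphi$ is linear. After mutation at $k$ it is therefore again a segment, parallel to $r$, which starts in the positive orthant and has one crossing less. Now use induction. For the second statement start in the negative orthant.
\end{proof}

\section{From cluster-tilting objects to cluster quivers}\label{sec4}
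In this section we attach to each reachable cluster-tilting object a quiver which follows the Fomin--Zelevinsky rule.

We prove Theorem \ref{test} by induction on $n$, the case $n\leq1$ being clear. \emph{In Sections \ref{sec4} to \ref{sec6} we assume that all reachable cluster-tilting objects satisfy $(*)$, and that $\C_R$ is of finite type for each reachable $R\neq0$.} The second assumption is the induction hypothesis, and both hold if $\C$ is of finite type. We may replace $T$ by any reachable cluster-tilting object. Note that the reachable chambers through a non-zero point cover a neighbourhood of that point, provided there is at least one.

Call an active vector $s\in N^+$ \emph{incoming} if $p(s)$ lies in a reachable wall with normal $s$. Its \emph{multiplicity} is the weight of this wall. To see that this is well defined, let $R$ give the smallest cone containing $p(s)$. Then $s$ is an inactive normal for $\G_R$, and Lemma \ref{plane} applies to $\C_R$.

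The quiver $Q=Q(T)$ has as vertices the incoming vectors, each repeated according to its multiplicity, and it has $[\omega(s,s')]_+$ arrows from $s$ to $s'$. We do not yet know that it is finite. A vertex of $Q$ is \emph{simple} if its vector is some $e_i$.

\begin{lem}\label{simple}
If $e_v$ is active, then it is incoming, with multiplicity $\ell_v$.
\end{lem}

\begin{proof}
Apply Lemma \ref{walk} in the reduction at $T_v$ to the restriction of $p(e_v)$. Each mutation takes place at a vertex $k$ with $\omega(e_v,e_k)<0$, so there is a single edge $k\to v$. By \eqref{newsimple}, $e_v$ is still the class of a simple module afterwards. The corresponding wall is labelled by $S_v$, so it has weight $\ell_v$. The form is unchanged by Lemma \ref{form}, and $\varphi$ is the identity near $p(e_v)$. At the end $p(e_v)$ lies in the wall of the positive orthant with normal $e_v$.
\end{proof}

\begin{prop}\label{mutation}
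Let $T'$ be the mutation of $T$ at $k$. The vertices of $Q(T')$ are obtained from those of $Q(T)$ by the rule
$$e_k\mapsto-e_k,\qquad s\mapsto s'=s+\ell_k[\omega(s,e_k)]_+e_k\quad(s\neq e_k).$$
So $Q(T')$ is the Fomin--Zelevinsky mutation of $Q(T)$ at all the copies of $e_k$. For $s\neq e_k$ we have $p(s')=\varphi(p(s))$.
\end{prop}

\begin{proof}
Lemma \ref{simple}, applied to $T$ and to $T'$, takes care of $e_k$. Let $s\neq e_k$. The formula for $p(s')$ is immediate from \eqref{phi}. One also checks from \eqref{phi} that $\varphi(\theta)(s')=\theta(s)$ for all $\theta$ near $p(s)$. So $\varphi$ takes a wall through $p(s)$ orthogonal to $s$ to a wall through $p(s')$ orthogonal to $s'$, of the same weight. The normal of the new wall is $s'$ and not $-s'$, because $s'$ and $s$ have the same values on the $[T_j]$ with $j\neq k$. The inverse of $\varphi$ gives the inverse correspondence. Computing $\omega$ on the new vectors gives the mutation rule.
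\end{proof}

If $e_k$ is inactive, then it is not a vertex of $Q$ and the mutation leaves $Q$ unchanged. From now on we follow the vertices of $Q$ through mutations by this rule. We can mutate only at simple vertices. Two consequences will be used constantly.
\begin{itemize}
\item[(A)] If two simple vertices are adjacent in $Q$, then both remain simple after mutation at either of them. This follows from $(*)$ and \eqref{newsimple}.
\item[(B)] Let $\Phi$ be a set of vertices of $\G$, and let $x$ be a vertex of $Q$ whose support meets $\Phi$. There is a sequence of mutations outside $\Phi$, each at a simple vertex with an arrow to $x$, after which $\omega(x,e_k)\geq0$ for all $k\notin\Phi$. The same holds with arrows and inequality reversed. This is Lemma \ref{walk} in the reduction at $\bigoplus_{i\in\Phi}T_i$.
\end{itemize}
Taking $x=e_v$ and $\Phi=\{v\}$, we see that a simple vertex can be made into a source by mutating only at vertices with an arrow to it, and that it stays simple on the way.

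We call a vertex of a quiver \emph{extremal} if it is a source or a sink.

\begin{lem}\label{link}
Let $I$ be a proper set of vertices of $\G$. Let $s$ be a normal of $\G_I$, of weight $\ell$, such that $p(s)\neq0$ but $\omega(s,e_i)=0$ for all $i\in I$. Then $s$ is incoming with multiplicity $\ell$, and it can be made simple by mutations at other vertices not adjacent to it. Every extremal vertex of $Q$ is of this form.
\end{lem}

\begin{proof}
Mutations in $I$ do not change the linear form $s$. By Lemma \ref{plane} and the connectedness of the exchange graph of $\G_I$, some sequence of them leads to a chamber with a wall in $s^\perp$ of weight $\ell$. After a shortest such sequence, $s$ is the class of a simple module. Apply Lemma \ref{simple} there, and go back using Proposition \ref{mutation}.

Let $s$ be extremal, and put $I=\{i\mid\omega(s,e_i)=0\}$ and $R=\bigoplus_{i\notin I}T_i$. Then $p(s)$ lies in the relative interior of the cone of $R$ or of $\Sigma R$. A wall through $p(s)$ with normal $s$ therefore gives a wall of $\G_I$.
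\end{proof}

\section{From cluster quivers to trees}
In this section we show that $Q$ can be mutated into a forest using only simple vertices. A cycle, not necessarily oriented, is \emph{full} if it has at least three vertices and there are no arrows between its non-consecutive vertices.

\begin{prop}\label{cycles}
Let $\alpha$ be a simple vertex of $Q$.
\begin{itemize}
\item[(a)] There is no multiple arrow at $\alpha$.
\item[(b)] There is no full cycle of which $\alpha$ is a source or a sink.
\end{itemize}
\end{prop}

\begin{proof}
(a) After mutating at $\alpha$ if necessary, assume that there are at least two arrows from $x$ to $\alpha$. Make $\alpha$ a source as in (B). A mutation at a vertex $k\neq x$ with $k\to\alpha$ does not decrease the number of arrows from $x$ to $\alpha$. So at some stage we mutate at $x$. At that stage $x$ and $\alpha$ are both simple, which contradicts $(*)$.

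(b) Among all reachable cluster-tilting objects, choose a counterexample with a cycle $C$ of least length $m$. Mutating at $\alpha$ if necessary, we may assume that $\alpha$ is a sink of $C$.

We first arrange that a neighbour of $\alpha$ on $C$ is simple. Follow the sequence (B) which makes $\alpha$ a source, and let $k\to\alpha$ be the next vertex to be mutated. If a copy of $k$ lies on $C$, we are done. If $\alpha$ is the only neighbour of $k$ on $C$, the mutation leaves $C$ unchanged and we continue. Otherwise let $y\neq\alpha$ be a neighbour of $k$ on $C$ as close to $\alpha$ as possible. The shorter arc from $\alpha$ to $y$, together with $k$, is a full cycle of length at most $\lfloor m/2\rfloor+2\leq m$ with $\alpha$ as a sink. We replace $C$ by this cycle and are done. The second case cannot occur at every step, since $\alpha$ ends as a source.

So $C$ contains a simple vertex $\beta$ with $\beta\to\alpha$. Next we arrange that one of $\alpha,\beta$, say $z$, is extremal in $C$ while the other, say $x$, is not. If both are extremal, then one of them has multiplicity one by $(*)$. Call it $z$ and mutate at it. Both vertices remain simple by (A).

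Let $y$ be the other neighbour of $x$ on $C$. Assume that $z$ is a sink of $C$, so that $y\to x\to z$; the other case is symmetric. Mutate at $x$. The vertex $z$ remains simple. If $m=3$, or if $x$ has multiplicity at least two, we obtain a multiple arrow from $y$ to $z$, contradicting (a). Otherwise the vertices of $C$ other than $x$ form a full cycle of length $m-1$ with $z$ as a sink, contradicting the choice of $m$.
\end{proof}

\begin{cor}\label{separate}
Let $\beta$ be an extremal vertex of $Q$. Then there is no multiple arrow at $\beta$, and the neighbours of $\beta$ lie in distinct components of $Q\setminus\beta$.
\end{cor}

\begin{proof}
Mutation at a vertex not adjacent to $\beta$ changes neither the arrows at $\beta$ nor the partition of $Q\setminus\beta$ into components. By Lemma \ref{link} we may therefore assume that $\beta$ is simple. A shortest path in $Q\setminus\beta$ joining two distinct neighbours of $\beta$ would give a full cycle in which $\beta$ is extremal. Now apply Proposition \ref{cycles}.
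\end{proof}

We call a quiver \emph{bipartite} if all its vertices are extremal.

\begin{prop}\label{tree}
Let $\alpha$ be a simple vertex of $Q$. There is a sequence of mutations in the component of $\alpha$, none of them at $\alpha$, after which this component is a bipartite tree.
\end{prop}

\begin{proof}
By (B) we can make $\alpha$ a source. Suppose that we have reached a stage with a connected set $Z\ni\alpha$ of extremal vertices of $Q$. Let $\Phi(Z)$ be the set of vertices $i$ of $\G$ with $\omega(z,e_i)\neq0$ for some $z\in Z$. Since the entries of each $p(z)$ have one sign, a vertex of $Q$ is adjacent to $Z$ exactly when its support meets $\Phi(Z)$.

Let $\beta\notin Z$ be adjacent to $z\in Z$. Assume that $z$ is a source; the other case is symmetric. Then
\begin{equation}\label{only}
\text{$z$ is the only neighbour of $\beta$ which lies in $Z$ or is adjacent to $Z$.}
\end{equation}
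Indeed, another such neighbour would connect $\beta$, through $Z$, to a second neighbour of $z$ within $Q\setminus z$, contradicting Corollary \ref{separate}.

Apply (B) to $\beta$ and $\Phi(Z)$ to achieve $\omega(\beta,e_k)\leq0$ for all $k\notin\Phi(Z)$. The mutations are at vertices $k\notin\Phi(Z)$ with $\beta\to k$. These are not adjacent to $Z$, and by \eqref{only} they are not in $Z$. So the vertices of $Z$ stay extremal, $\Phi(Z)$ is unchanged, and \eqref{only} continues to hold. For $i\in\Phi(Z)$ the vertex $e_i$ is adjacent to $Z$, so \eqref{only} gives $\omega(\beta,e_i)\leq0$ as well. Hence $\beta$ is now a sink, and we can add it to $Z$.

If this step needed any mutation, then the restriction of $p(\beta)$ to the vertices outside $\Phi(Z)$ was non-zero. It is still non-zero at the end, so $\Phi(Z\cup\{\beta\})$ is strictly larger than $\Phi(Z)$. Choose a stage and a set $Z$ with $\Phi(Z)$ as large as possible. From then on vertices can be added without any mutation, so every vertex of the component is extremal. It is a tree by Corollary \ref{separate}.
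\end{proof}

Every vertex of $Q$ is active, hence adjacent to a simple vertex. So $Q$ has finitely many components. Treating them one at a time, we can make $Q$ a bipartite forest.

\section{From trees to Dynkin diagrams}\label{sec6}
In this section we prove Theorems \ref{test} and \ref{list}. We choose $T$ so that $Q=Q(T)$ is a bipartite forest. If $\G$ is not connected, its blocks are of the form $\G_I$, its fan is the product of theirs, and both theorems follow by induction. The case $\omega=0$ has been settled. So we assume that $\G$ is connected and $\omega\neq0$.

A \emph{core} is a connected component of the graph formed by the vertices of $\G$ and the double edges.

\begin{lem}\label{cores}
\begin{itemize}
\item[(a)] Let $s$ be a vertex of $Q$. The active vertices $i$ in its support have coefficient $1$, and the set of neighbours of $s$ is the disjoint union of the sets of neighbours of these $e_i$. The support of $s$ lies in a core.
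\item[(b)] The form $\omega$ vanishes on each core $K$. The vertices of $Q$ supported on $K$ are the normals of $\G_K$ having an active vertex in their support, with the weights as multiplicities. The sum of the $e_i$ along a path of double edges without repeated vertices is a normal.
\item[(c)] The quiver $Q$ is a finite tree.
\end{itemize}
\end{lem}

\begin{proof}
(a) Write $s=\sum m_ie_i$ and let $x$ be a vertex of $Q$. The terms of $\omega(s,x)=\sum m_i\omega(e_i,x)$ all have the same sign, since $x$ is extremal, and their sum is $0$ or $\pm1$. This gives the first sentence. If two vertices of the support were joined by a single edge, they would form a triangle in $Q$ with $s$. The support is connected in the quiver of $\G$, since $s$ is the dimension vector of a brick. So it is connected by double edges.

(b) Suppose that $\omega$ vanishes on $I$. A normal of $\G_I$ with an active vertex in its support is active, as there is no cancellation in the sum above. It is a vertex of $Q$ by Lemma \ref{link}. Given a path of double edges in $I$, choose one arrow from each edge, in alternating directions. Put $\Bbbk$ at each vertex of the path and the identity on the chosen arrows. This representation has radical square zero, so it is a $\G_I$-module. It is stable on a non-empty open subset of the hyperplane orthogonal to its dimension vector. Since the fan of $\G_I$ is finite and complete, this dimension vector is a normal.

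In particular a double edge $i\dbl i'$ with $i$ active gives a vertex $e_i+e_{i'}$ of $Q$. Suppose that $j\dbl j'$ is also a double edge and that $i,j$ are joined by a single edge. By (a), the vertices $e_i$, $e_j$, $e_i+e_{i'}$, $e_j+e_{j'}$ would form a cycle in $Q$. Hence $\omega$ vanishes on each core. The remaining assertion follows from (a) and Lemma \ref{link}, since a normal of $\G_I$ supported on $K\subseteq I$ is a normal of $\G_K$ with the same weight.

(c) Finiteness follows from (a) and (b). Two active vertices in one core lie in the same component of $Q$, because the sum along a path between them is adjacent to the neighbours of both. Since $\G$ is connected, all simple vertices lie in one component. Hence $Q$ is connected.
\end{proof}

Write $\Delta=Q(T)$. Let $\C_\Delta$ be the cluster category \cite{bmrrt} of $H=\Bbbk\Delta$, with cluster-tilting object $\widetilde T=H$. A sequence of mutations from $T$ to $T'$ lifts to $\C_\Delta$: at each step we mutate at all copies of the given vertex. By Proposition \ref{mutation} and \cite{bmr}, the result $\widetilde T'$ has quiver $Q(T')$.

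Define $\rho\colon M_\RR\to K_0(\add\widetilde T)_\RR$ by $\rho(\theta)=(\theta(s))_{s\in\Delta_0}$, and likewise for each $T'$. With the notation of Proposition \ref{mutation}, for $s\neq e_k$ we have
$$\varphi(\theta)(s')=\theta(s)+\ell_k\bigl([\theta(e_k)]_+[\omega(e_k,s)]_+-[-\theta(e_k)]_+[\omega(s,e_k)]_+\bigr).$$
This is the Dehy--Keller rule in $\C_\Delta$, applied once for each copy of $e_k$. So the maps $\rho$ commute with the changes of index in the two categories. The positive orthant for $T'$ is cut out by the vertices of $Q(T')$ and the inactive simple classes, and the maps $\varphi$ preserve inactive linear forms. We conclude:
\begin{equation}\label{section}
\parbox{0.85\textwidth}{The chamber of $T'$ is the preimage under $\rho$ of the chamber of $\widetilde T'$, intersected with some half-spaces given by inactive normals.}
\end{equation}
By Lemma \ref{inactive}, each $\widetilde T'$ therefore arises from only finitely many $T'$.

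\begin{prop}\label{dynkin}
The tree $\Delta$ is a Dynkin diagram.
\end{prop}

\begin{proof}
Suppose first that $\rho$ has rank two. Then the vertices of $\Delta$ are supported on a single edge $a-c$. By Lemma \ref{cores}(a) they are the copies of $e_a$ and $e_c$, and $\Delta$ is Dynkin by $(*)$. So assume that $\rho$ has rank at least three and that $\Delta$ is not Dynkin. We derive a contradiction in three steps.

\emph{Step 1: all summands of the objects $\widetilde T'$ are transjective}, that is, they lie in the Auslander--Reiten component of $\widetilde T$.

A summand created by a mutation corresponds to a simple vertex at that moment. By Proposition \ref{tree}, it is also a summand of a cluster-tilting object of $\C_\Delta$ with a connected bipartite quiver. At an extremal vertex one exchange triangle has middle term zero, so the other one is almost split. Mutating repeatedly at all sinks, or at all sources, we see that the shifts of the summands of this object make up an Auslander--Reiten component. It has finitely many $\tau$-orbits. The regular components have infinitely many, so it is the transjective component.

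\emph{Step 2: a projection to the plane.}

Give each transjective object a \emph{position} in $\ZZ$, so that irreducible maps raise it by one and the simple projective $H$-modules have position $0$. The other indecomposable projectives have position $1$, and the objects of position $m\geq0$ are preprojective modules. Almost all preprojective modules are sincere \cite[Chapter IX]{ass}. So there is a number $w\geq1$ such that the positions of two transjective summands of a rigid object differ by at most $w$.

Let $(\delta_s)$ be a positive eigenvector of the adjacency matrix of $\Delta$. Its eigenvalue $\lambda$ is at least $2$. Define vectors in $\RR^2$ by $u_0=(1,0)$, $u_1=(0,1)$ and $u_{m+1}=\lambda u_m-u_{m-1}$. They turn strictly anticlockwise and lie in an open half-plane. Let $\delta\colon K_0(\add\widetilde T)_\RR\to\RR^2$ be the linear map sending the projective at $s$ to $\delta_su_0$ or $\delta_su_1$, according to its position. The index is additive on almost split sequences of preprojective modules. Hence $\delta$ sends the index of the object of position $m\geq0$ in the orbit of $s$ to $\delta_su_m$.

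For every $m\geq0$, the sum of the objects of positions $m$ and $m+1$ is some $\widetilde T'$. To see this, let $I$ be the union of the supports of the sinks of $\Delta$. By Lemma \ref{cores}, $\omega$ vanishes on $I$, and the sinks are exactly those normals of $\G_I$ which are active for $\G$. The fan of $\G_I$ is an arrangement, and a generic segment from its positive to its negative orthant crosses each hyperplane once. The corresponding sequence mutates each sink once. The new quiver is bipartite again, so we can repeat this.

\emph{Step 3: a half-line which cannot exist.}

Fix $m>2w$, and let $\theta$ be an interior point of a chamber lying over the positions $m$ and $m+1$. Then $\delta\rho(\theta)$ lies strictly between $u_m$ and $u_{m+1}$. Since $\rho$ has rank at least three, there is $z\in M_\RR$ with $\rho(z)\neq0$ and $\delta\rho(z)=0$. Put $\theta_t=\theta+tz$ for $t\geq0$, so that $\delta\rho(\theta_t)=\delta\rho(\theta)$.

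Let $\mathcal U$ be the union of the reachable chambers for which some $\widetilde T'$ has all its positions between $m-w$ and $m+w$. By \eqref{section} this is a finite union of closed cones, and it contains $\theta$. Suppose $\theta_t\in\mathcal U$, and let $T''$ be reachable with $\theta_t$ in its chamber. The chamber of $\widetilde T''$ contains the non-zero vector $\rho(\theta_t)$. So $\widetilde T''$ shares a summand with one of the objects $\widetilde T'$ above, and all its positions are at least $m-2w>0$. The value of $\delta\rho(\theta_t)$ now forces $\widetilde T''$ to have a summand of position at most $m$ and one of position at least $m+1$. Hence the chamber of $T''$ belongs to $\mathcal U$. These chambers cover a neighbourhood of $\theta_t$.

So the set of $t\geq0$ with $\theta_t\in\mathcal U$ is open and closed, and the whole half-line lies in $\mathcal U$. It follows that $z\in\mathcal U$. Then $\rho(z)$ is a non-zero combination of indices of preprojective modules, with non-negative coefficients. This gives $\delta\rho(z)\neq0$, a contradiction.
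\end{proof}

\begin{proof}[Proof of Theorem \ref{test}]
Since $\Delta$ is Dynkin, $\C_\Delta$ has finitely many cluster-tilting objects. By \eqref{section} and Lemma \ref{inactive}, only finitely many cluster-tilting objects of $\C$ are reachable. So $\C$ is of finite type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{list}]
By \eqref{section} and Lemma \ref{plane}, the fan of $\G$ is the pull-back of the cluster fan of $\Delta$, cut by the hyperplanes of the inactive normals. As in Lemma \ref{cores}(a) there is no cancellation in $p(s)$ for $s\in N^+$. So the inactive normals are the normals supported on inactive vertices. It remains to determine the cores and the vertices of $\Delta$.

For each active $i$ fix one copy of $e_i$. Call these vertices of $\Delta$ \emph{principal}, and the others \emph{extra}. Let $s$ be extra and let $a$ be an active vertex in its support. All neighbours of $e_a$ are neighbours of $s$, so $e_a$ is a leaf of the tree. By Lemma \ref{cores}(a) we get:
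\begin{equation}\label{leaf}
\parbox{0.85\textwidth}{Each neighbour of an extra vertex $s$ is adjacent to a principal leaf $e_a$, with $a$ in the support of $s$.}
\end{equation}
Each core $K$ contains an active vertex $a$, since $\G$ is connected. By Lemma \ref{cores}(b), at least $|K|$ vertices of $\Delta$ have $a$ in their support, and they have a common neighbour. Recall that $\Delta$ has at most one vertex of degree three and none of higher degree.

\emph{Case 1: some core $K$ has two active vertices $a$ and $b$.}

Then $e_a$ and $e_b$ are leaves. Their neighbours $c_1$ and $d$ are distinct, by Lemma \ref{cores}(a) applied to a path from $a$ to $b$. Both have degree at least $|K|$, so $K=\{a,b\}$. The vectors supported on $K$ are $e_a$, $e_b$ and $e_a+e_b$, and the last has multiplicity one because $\Delta$ is a tree. Thus $\Delta$ contains the path
$$e_b-d-(e_a+e_b)-c_1-e_a,$$
and further vertices can be attached only at $c_1$ or $d$. Up to exchanging $a$ and $b$, either there are none, or there is a third arm at $c_1$ of length one or two.

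By \eqref{leaf}, the vertices $c_1$ and $d$ are principal, and so are the vertices of an arm of length two. The vertex of an arm of length one is principal or is a second copy of $e_a$. There are no other extra vertices, so all other cores are single vertices. We obtain the rows $A_5^\circ$, $E_7^\circ$, $D_6^\circ$ and $B_5^\circ$.

\emph{Case 2: each core has exactly one active vertex.}

If there are no extra vertices, then the quiver of $\G$ is $\Delta$. Otherwise $\Delta$ has two leaves with a common neighbour, so it is $D_n$ with $n\geq3$. Exactly one active vertex $a$ lies in the support of more than one vertex of $\Delta$. It lies in two, or possibly in three if $n=4$. Let $K$ be its core; the other cores are single vertices. If $K=\{a\}$, we get the rows of type $B$ and $G_2$.

Let $K=\{a,g\}$. The normals of $\G_K$ other than $e_g$ have the form $e_a+je_g$. Consecutive normals form a basis, so $j$ runs through an interval $0,1,\dots,j_0$ with $j_0\geq1$. We claim that $j_0=1$.

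If not, there is a module $E_2$ of dimension vector $e_a+2e_g$ which is stable for some $\theta$ with $\theta(e_a)<0$. Its socle is $S_a$. Since $\Ext^1(S_g,S_a)$ is one-dimensional and $E_2$ is indecomposable, $E_2/S_a$ is a non-split self-extension of $S_g$. The submodule $E\subset E_2$ of length two is the brick of a wall with normal $e_a+e_g$. Pull back $0\to E\to E_2\to S_g\to0$ along $E\to S_g$. The resulting self-extension of $E$ has $E_2/S_a$ as a factor module, which $E\oplus E$ does not. So $\Ext^1(E,E)\neq0$, and $e_a+e_g$ has multiplicity at least two. Then four vertices have $a$ in their support, which is impossible.

Hence $j_0=1$, and the multiplicities of $e_a$ and $e_a+e_g$ are $(1,1)$, $(2,1)$ or $(1,2)$. Mutation at $g$ exchanges the last two possibilities. We get the rows $D_n^\flat$ and $B_3^\flat$.

Finally let $|K|=3$. If both inactive vertices were joined to $a$, there would be four paths of double edges containing $a$. So $K$ is $h\dbl g\dbl a$. The vertices containing $a$ are $e_a$, $e_a+e_g$ and $e_a+e_g+e_h$, each with multiplicity one. The normals supported on $\{g,h\}$ include $e_g$, $e_h$ and $e_g+e_h$. Take a chamber of the plane arrangement formed by all such normals. Over it, the values of $\theta$ on the three vertices containing $a$ have a fixed order $x<y<z$. The regions $x<0<y$ and $y<0<z$ over it are chambers of $\G_K$, so they are simplicial. This forces $y-x$ and $z-y$ to be the two walls of the chosen chamber. So there are no further normals on $\{g,h\}$, and we get the row $D_4^\sharp$.
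\end{proof}

\section{The algebras of the list}\label{sec7}
In this final section we show that the table has no superfluous rows.

\begin{thm}\label{real}
Let $\Bbbk$ have characteristic zero. Each row of the table occurs for a category $\C$ of finite type in which $\G$ is a Jacobian algebra.
\end{thm}

\begin{proof}
The first row is given by cluster categories. For the other rows take the quiver in the table, oriented so that each core is a source or a sink as a whole. We add loops and a potential $W$ on the core $K$ containing $a$. Put $m=\ell_a$, and compose arrows as maps.
\begin{itemize}
\item[(I)] If $K=\{a\}$, take a loop $t$ and $W=t^{m+1}$.
\item[(II)] If $|K|=2$, call the second vertex $b$, with arrows $x\colon b\to a$ and $y\colon a\to b$. For $m=1$ take $W=(xy)^2$ and write $t=xy$. For $m=2$ take a loop $t$ at $a$ and $W=\frac13t^3-txy$. In both cases the relations are $xy=t^m$, $tx=0$ and $yt=0$.
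\item[(III)] For $D_4^\sharp$ take arrows $x\colon a\to g$ and $y\colon h\to g$, with reverse arrows $x^*,y^*$. Put $u=xx^*$, $v=yy^*$ and $W=\frac12u^2+uv+v^2$. The relations are $(u+v)x=0=x^*(u+v)$ and $(u+2v)y=0=y^*(u+2v)$.
\end{itemize}
The Jacobian algebra $\G$ is finite-dimensional. In (III) this holds because the cycles at $g$ generate a factor algebra of $\Bbbk[u,v]/(u(u+v),v(u+2v))$. So $\G$ comes from a cluster-tilting object in a Hom-finite 2-Calabi--Yau category \cite{am2,ky}. To prove finite type, it suffices to bound the dimension of a brick $S$. Write $n_i$ for its dimension at $i$.

In (I) and (II), let $L$ be the restriction of $S$ to $K$. The group $\operatorname{Aut}(L)\times\prod_{i\notin K}\mathrm{GL}_{n_i}$ acts on the space of linear maps along the single edges, and the stabilizer of $S$ has dimension one. Hence
\begin{equation}\label{count}
\dim\End(L)+\sum_{i\notin K}n_i^2-\sum_{i-j}n_in_j\leq1.
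\end{equation}
We find real numbers $\xi_s$, indexed by the vectors of the row supported on $K$ (including $e_g$ if it is present), with $\sum\xi_ss=\udim L$ and $\dim\End(L)\geq\sum\xi_s^2$. Put $\xi_{e_i}=n_i$ for $i\notin K$. The left side of \eqref{count} is then at least the value at $\xi$ of the Tits form of $\Delta$, or of $\Delta\sqcup A_1$. This form is positive definite, so $\udim S$ is bounded.

Let $\lambda_i=\dim\operatorname{Ker}t^i-\dim\operatorname{Ker}t^{i-1}$ on $L_a$. The centralizer of $t$ has dimension $\sum\lambda_i^2$. In (I) we take $\xi=(\lambda_1,\dots,\lambda_m)$.

In (II) we have $t^{m+1}=0$. Put $\mu=\lambda_{m+1}$, which is the rank of $t^m$, and let $r$ be the rank of $x$. For fixed $t$ and $r$, we choose in turn the image of $x$ between $\operatorname{Im}t^m$ and $\operatorname{Ker}t$, then $x$, then $y$. So the pairs $(x,y)$ form a variety of dimension
$$(r-\mu)(\lambda_1-r)+n_br+\lambda_1(n_b-r).$$
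Put $r_1=r-\mu$, $r_2=n_b-r$ and $\nu=(r_1+r_2)/2$. Comparing with the dimension of an orbit gives
\begin{align*}
\dim\End(L)&\geq\sum_{i=1}^{m+1}\lambda_i^2+r_1^2+r_1r_2+r_2^2-2\nu(\lambda_1-\mu)\\
&\geq(\lambda_1-\nu)^2+\sum_{i=2}^m\lambda_i^2+(\mu+\nu)^2+\nu^2,
\end{align*}
since $r_1^2+r_1r_2+r_2^2\geq3\nu^2$. We assign $\lambda_1-\nu,\lambda_2,\dots,\lambda_m$ to the copies of $e_a$, the number $\mu+\nu$ to $e_a+e_b$, and $\nu$ to $e_b$.

In (III) the element $u+v-y^*y$ is central and nilpotent, so it annihilates $S$. Thus $S$ satisfies $xx^*+yy^*=0$ and $y^*y=0$. If $n_a=0$, then $S$ is simple or is a module over the preprojective algebra of type $A_2$. Suppose $n_a\neq0$. Under the trace pairing, the cokernel of the differential of these two equations at $S$ is dual to the space of endomorphisms of $S$ vanishing at $a$ and $c_1$. This space is zero. So the equations define a smooth variety of the expected dimension near $S$, and comparison with the orbit of $S$ gives
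$$n_{c_1}^2-n_{c_1}n_a+(n_a-n_g)^2+(n_g-n_h)^2+n_h^2\leq1.$$
The left side is the Tits form of $D_4$ in suitable coordinates, so again $\udim S$ is bounded.

It remains to identify the row. An incoming vector $s$ is the dimension vector of a brick $S$ which is $p(s)$-semistable. The part $S'$ of $S$ on the cores which are sinks is a submodule, and $p(s)(S')=\sum_{i-j}n_in_j$, summed over the single edges. This must vanish, so $S$ is supported on one core. Hence $Q(T)$ is bipartite, and Section \ref{sec6} applies to $T$ itself. The row is determined by the quiver, by $\ell_a=m$, and in (II) by the multiplicity of $e_a+e_b$. This multiplicity is one, since the relations show that the module of dimension vector $e_a+e_b$ with $x\neq0$ has no self-extensions.
\end{proof}

We close with an example and a question. Take the quiver
$$d_2-d_1-b\dbl a-c_1-c_2,$$
oriented as above, with potential $(xy)^2$ on the double edge. Factoring out any one vertex gives an algebra of finite type, with blocks of type $D_6^\circ$, $D_4^\flat$ or $A$. If the algebra itself were of finite type, then $Q(T)$ would be bipartite by the last paragraph of the proof, and by Lemma \ref{cores} it would contain $\widetilde D_6$. This contradicts Proposition \ref{dynkin}. So the algebra is minimal infinite with respect to the number of cluster-tilting objects, although its quiver becomes $A_3\sqcup A_3$ when the 2-cycle is cancelled. It would be interesting to list all such algebras, and so to extend the lists compared in \cite{brs} to arbitrary 2-Calabi--Yau categories.

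\begin{thebibliography}{BMRRT}
\bibitem[AIR]{air} T. Adachi, O. Iyama, I. Reiten, \emph{$\tau$-tilting theory}, Compos. Math. 150 (2014).
\bibitem[Am1]{am1} C. Amiot, \emph{On the structure of triangulated categories with finitely many indecomposables}, Bull. Soc. Math. France 135 (2007).
\bibitem[Am2]{am2} C. Amiot, \emph{Cluster categories for algebras of global dimension 2 and quivers with potential}, Ann. Inst. Fourier 59 (2009).
\bibitem[As]{as} S. Asai, \emph{The wall-chamber structures of the real Grothendieck groups}, Adv. Math. 381 (2021).
\bibitem[ASS]{ass} I. Assem, D. Simson, A. Skowro\'nski, \emph{Elements of the representation theory of associative algebras, Vol. 1}, Cambridge University Press, 2006.
\bibitem[Au]{au} J. August, \emph{On the finiteness of the derived equivalence classes of some stable endomorphism rings}, Math. Z. 296 (2020).
\bibitem[BO]{bo} M. A. Bertani-{\O}kland, S. Oppermann, \emph{Mutating loops and 2-cycles in 2-CY triangulated categories}, J. Algebra 334 (2011).
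\bibitem[BST]{bst} T. Br\"ustle, D. Smith, H. Treffinger, \emph{Wall and chamber structure for finite-dimensional algebras}, Adv. Math. 354 (2019).
\bibitem[BMRRT]{bmrrt} A. B. Buan, B. Marsh, M. Reineke, I. Reiten, G. Todorov, \emph{Tilting theory and cluster combinatorics}, Adv. Math. 204 (2006).
\bibitem[BMR]{bmr} A. B. Buan, B. Marsh, I. Reiten, \emph{Cluster mutation via quiver representations}, Comment. Math. Helv. 83 (2008).
\bibitem[BRS]{brs} A. B. Buan, I. Reiten, A. I. Seven, \emph{Tame concealed algebras and cluster quivers of minimal infinite type}, arXiv:math/0512137.
\bibitem[BIKR]{bikr} I. Burban, O. Iyama, B. Keller, I. Reiten, \emph{Cluster tilting for one-dimensional hypersurface singularities}, Adv. Math. 217 (2008).
\bibitem[Cu]{cu} M. Cuntz, \emph{Crystallographic arrangements: Weyl groupoids and simplicial arrangements}, Bull. London Math. Soc. 43 (2011).
\bibitem[CH]{ch} M. Cuntz, I. Heckenberger, \emph{Finite Weyl groupoids}, J. Reine Angew. Math. 702 (2015).
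\bibitem[DK]{dk} R. Dehy, B. Keller, \emph{On the combinatorics of rigid objects in 2-Calabi--Yau categories}, Int. Math. Res. Not. (2008).
\bibitem[DIJ]{dij} L. Demonet, O. Iyama, G. Jasso, \emph{$\tau$-tilting finite algebras, bricks, and $g$-vectors}, Int. Math. Res. Not. (2019).
\bibitem[Fe]{fei} J. Fei, \emph{Tropical $F$-polynomials and general presentations}, J. London Math. Soc. 107 (2023).
\bibitem[FZ]{fz} S. Fomin, A. Zelevinsky, \emph{Cluster algebras II: Finite type classification}, Invent. Math. 154 (2003).
\bibitem[GHKK]{ghkk} M. Gross, P. Hacking, S. Keel, M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).
\bibitem[HY]{hy} M. Haerizadeh, T. Yurikusa, \emph{Finite-dimensional Jacobian algebras: Finiteness and tameness}, arXiv:2507.04570.
\bibitem[HV]{hv} D. Happel, D. Vossieck, \emph{Minimal algebras of infinite representation type with preprojective component}, Manuscripta Math. 42 (1983).
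\bibitem[IY]{iy} O. Iyama, Y. Yoshino, \emph{Mutation in triangulated categories and rigid Cohen--Macaulay modules}, Invent. Math. 172 (2008).
\bibitem[Ja]{ja} G. Jasso, \emph{Reduction of $\tau$-tilting modules and torsion pairs}, Int. Math. Res. Not. (2015).
\bibitem[KY]{ky} B. Keller, D. Yang, \emph{Derived equivalences from mutations of quivers with potential}, Adv. Math. 226 (2011).
\bibitem[KS]{ks} M. Kontsevich, Y. Soibelman, \emph{Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry}, in: Homological mirror symmetry and tropical geometry, Springer, 2014.
\bibitem[LM]{lm} D. Labardini-Fragoso, L. Mou, \emph{Gentle algebras arising from surfaces with orbifold points of order 3, Part I: scattering diagrams}, arXiv:2203.11563.
\bibitem[Pa]{pa} Y. Palu, \emph{Cluster characters for 2-Calabi--Yau triangulated categories}, Ann. Inst. Fourier 58 (2008); numbering as in arXiv:math/0703540.
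\bibitem[Se]{se} A. I. Seven, \emph{Recognizing cluster algebras of finite type}, Electron. J. Combin. 14 (2007).
\end{thebibliography}

\end{document}
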